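\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\DD{\mathbb{D}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\def\cF{\mathcal{F}}
\def\cE{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\He{\mathsf{H}}
\def\Lam{\Lambda}
\def\lan{\langle}
\def\ran{\rangle}
\def\ra{\rightarrow}
\def\ov{\overline}
\def\FJ{\mathrm{FJ}}
\def\BC{\mathrm{BC}}
\def\Div{\mathrm{Div}^1}
\def\Hom{\mathrm{Hom}}
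\def\Spd{\mathrm{Spd}\,}
\def\res{\mathrm{res}}

\begin{document}

\title[Compactification of unitary Rapoport-Zink spaces]{Compactification and hidden symmetry of some unitary group Rapoport-Zink spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the basic unitary group Rapoport-Zink space of signature $(1,n-1)$ at infinite level. We prove that its quotient by the Weil descent datum is a dense open subspace of a proper diamond $\cQ_n$. The action of the two unitary groups in $n$ variables extends to an action on $\cQ_n$ of a unitary group in $2n$ variables, for which the boundary components and the Kudla-Rapoport divisors form a single orbit. By decomposing $\cQ_n$ into cells we compute its $\ell$-adic cohomology in every degree: it consists of theta lifts of trivial representations. We deduce which classes are detected by special cycles, and we determine by local methods all characters of the Weil group which occur in the supercuspidal cohomology of the tower.
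\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The cohomology of Rapoport-Zink spaces is expected to realize local Langlands correspondences, and one would like to see this in the local geometry, without passing through Shimura varieties. A basic obstacle is that these spaces are not proper. For the Lubin-Tate tower one has at least an explicit ambient space: by Weinstein \cite{We}, the space at infinite level is cut out of a perfectoid ball by a determinant equation.

The next case is that of unramified unitary groups with signature $(1,n-1)$. In \cite{Sh}, Shen dealt with the lack of properness from the inside. He used Harder-Narasimhan filtrations of finite flat group schemes to cover the space by translates of a relatively compact domain, and applied this to a Lefschetz trace formula. Both aspects of his work have since been treated for general groups. Mieda \cite{Mi} and Shram \cite{Shr} determined when a compact fundamental domain exists. Hansen-Kaletha-Weinstein \cite{HKW} proved a trace formula which computes the elliptic part of the alternating sum of the cohomology, without the Weil group action. For unitary groups, the Weil group action has been studied through Shimura varieties and the classification of automorphic representations, see \cite{Fa}, \cite{BN}, \cite{BHN}, \cite{Pe}, and also \cite{DHKZ}, \cite{ShW}. Local computations are available at hyperspecial level \cite{Mu} and near unramified CM points \cite{Ta}.

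In this article we approach the same tower from the outside. We show that at infinite level it has a natural compactification, that this compactification has a much larger group of symmetries than the tower, and that the extra symmetry is enough to compute its cohomology.
\\

Let $p>2$, let $F|\Q_p$ be a finite extension with uniformizer $\varpi$ and residue field $\F_q$, and let $E|F$ be the unramified quadratic extension. Let $V,V'$ be the two skew-hermitian spaces of dimension $n$ over $E$, in either order, and set $G=U(V)$, $J_b=U(V')$. We use the same symbol for an algebraic group and its group of $F$-points. Let $\M_\infty\ra\Spd\breve E$ be the associated basic Rapoport-Zink space of signature $(1,n-1)$ at infinite level. By its Weil descent datum it is the pullback of a space
\[\N\longrightarrow \Div=\Spd\breve E/\varphi_E^{\Z},\]
which classifies certain meromorphic isometries $\alpha:V\otimes\cO\dashrightarrow V'\otimes\cO$ on the Fargues-Fontaine curve of $E$. The cohomology of $\N$ is the cohomology of the Weil group $W_E$ with coefficients in the geometric cohomology of the tower.

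The space $W_n=V\oplus(-V')$ is the skew-hermitian space of dimension $2n$ which has no Lagrangian subspace. We let $\cQ_n$ be the moduli space of Lagrangian subbundles
\[\cF\subset W_n\otimes\cO,\qquad \deg\cF=-1.\]
It carries an action of $U(W_n)$. For a totally isotropic subspace $Y\subset W_n$, let $\cZ(Y)\subset\cQ_n$ be the closed subspace where $\cF\supset Y\otimes\cO$. It is isomorphic to $\cQ_{n-\dim Y}$.

\begin{theorem}\label{A}
\begin{enumerate}
\item After base change to any algebraically closed perfectoid field over $\ov\F_q$, the space $\cQ_n$ is a proper spatial diamond.
\item Taking the graph of $\alpha$ identifies $\N$, equivariantly for $G\times J_b\subset U(W_n)$, with a dense open subspace of $\cQ_n$. The boundary is the union of the $\cZ(Y)$ for the isotropic lines $Y$ contained in $V$ or in $V'$.
\item For any other isotropic line $Y=E(v,v')$, the intersection $\cZ(Y)\cap\N$ is the special divisor $\{\alpha(v)=v'\}$. In particular $U(W_n)$ acts on the complement in $\N$ of all special divisors.
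\end{enumerate}
\end{theorem}

The loci in (3) are the infinite level form of the divisors of Kudla-Rapoport \cite{KR}. The new symmetries do not preserve the map to $\Div$, so they are symmetries in characteristic $p$ only.

Fix a prime $\ell\neq p$. Representations and cohomology have coefficients in an algebraic closure $L$ of $W(\ov\F_\ell)[1/\ell]$, and characters are smooth and take unit values. The line bundle $\det\cF$ attaches to each character $\chi$ of $E^\times$ an equivariant local system $\cL_\chi$ of rank one on $\cQ_n$. Its restriction to $\N$ is the character of $W_E$ given by class field theory. Let $\gamma$ be the unramified character with
\[\gamma(\varpi)=-q^{-1}.\]
For a character $\nu$ of the group $E^1$ of elements of norm one, put $\nu_E(t)=\nu(t/\bar t)$. For a hermitian space $A$, let $R_n(A)$ be the space of $U(A)$-coinvariants of the Weil representation of $U(A)\times U(W_n)$, that is, the theta lift of the trivial representation. It is irreducible if $\dim A\leq n-1$. We put $R_n(k)=\bigoplus_{\dim A=k}R_n(A)$. Thus $R_n(0)$ is trivial, and $R_n(k)$ has two summands for $k\geq1$.

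\begin{theorem}\label{B}
For $0\leq k\leq n-1$ there are isomorphisms of representations of $U(W_n)$
\[\begin{split}
H^i(\cQ_n,\cL_{\gamma^k\nu_E})&\simeq R_n(k)\otimes\nu(\det)\qquad (i=k,\ k+1),\\
H^i(\cQ_n,\cL_{\gamma^{2n-k}\nu_E})&\simeq R_n(k)\otimes\nu(\det)\qquad (i=2n-k-1,\ 2n-k).
\end{split}\]
For all other pairs $(i,\chi)$ we have $H^i(\cQ_n,\cL_\chi)=0$. For $1\leq k\leq n-1$, the group $H^k(\cQ_n,\cL_{\gamma^k})$ is spanned by cup products of classes in $H^1(\cQ_n,\cL_\gamma)$.
\end{theorem}

We call $\cZ(Y)$ a special cycle of codimension $j$ if $Y$ is the graph of an isometry between nondegenerate subspaces of $V$ and $V'$ of dimension $j$. Special cycles detect exactly one of the two summands.

\begin{corollary}\label{C}
Let $2\leq 2j\leq n-1$, and let $A^+$, $A^-$ be the split and the non-split hermitian space of dimension $2j$. A class in
\[H^{2n-2j}(\cQ_n,\cL_{\gamma^{2n-2j}})\simeq R_n(A^+)\oplus R_n(A^-)\]
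vanishes on all special cycles of codimension $j$ if and only if it lies in $R_n(A^-)$.
\end{corollary}

We now return to the tower $(\M_K)_{K\subset G}$. For irreducible supercuspidal representations $\pi$ of $G$ and $\rho$ of $J_b$, consider the finite dimensional representations of $W_E$
\[U^i(\pi,\rho)=\Hom_{G\times J_b}\big(\pi\boxtimes\rho^\vee,\ \varinjlim_KH^i_c(\M_K\times\mathbb{C}_p,L)\big).\]

\begin{theorem}\label{D}
A character $\xi$ of $W_E$ is a subquotient of $U^i(\pi,\rho)$ if and only if the following conditions hold:
\begin{enumerate}
\item $i=n-1$, and $\xi=\gamma^{1-n}\nu_E$ for a character $\nu$ of $E^1$;
\item for some hermitian space $A$ of dimension $n-1$, the theta lifts of $\pi\otimes\nu(\det)$ and $\rho\otimes\nu(\det)$ to $U(A)$ are nonzero and isomorphic.
\end{enumerate}
In this case $\xi$ has multiplicity one.
\end{theorem}

Here uniformizers correspond to geometric Frobenius elements. When the $L$-parameters are supercuspidal, this theorem overlaps with the known cases of the Kottwitz conjecture. We make no assumption on the parameters, we treat each degree separately, and we use no global result. On the other hand, we obtain nothing about the irreducible constituents of $U^i(\pi,\rho)$ of dimension greater than one.
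\\

The proofs rest on the absence of a rational Lagrangian in $W_n$. First, this prevents $\cF$ from degenerating, which gives properness. Second, it implies that the complement of $\cZ(Y)\simeq\cQ_n$ in $\cQ_{n+1}$ is a single cell, fibered over $\cQ_n$. The fibers are spaces of sections of a Heisenberg group modulo a Lagrangian, and we show that their first cohomology realizes the Weil representation. This gives classes in $H^1(\cQ_n,\cL_\gamma)$. It also expresses the Fourier-Jacobi coefficients and a Jacquet module of the cohomology of $\cQ_{n+1}$ through the cohomology of $\cQ_n$, so that one can argue by induction.

Several ideas come from elsewhere. The embedding by graphs is that of the doubling method of Piatetski-Shapiro and Rallis \cite{GPR}. Geometric Weil representations were constructed for algebraic curves by Lysenko \cite{Ly} and for finite unitary groups by Imai-Tsushima \cite{IT}. The vanishing used in lemma \ref{rankone} is a simple instance of the orthogonality behind the Fourier transform of Ansch\"utz-Le Bras \cite{AL}. Theorem \ref{B} and corollary \ref{C} should be compared with the results of Kudla-Millson \cite{KM} and Bergeron-Millson-Moeglin \cite{BMM} for complex ball quotients.

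The plan of the paper is the following. In section 2 we construct $\cQ_n$ and prove theorem \ref{A}. In section 3 we describe its cells. Section 4 collects what we need on Weil representations. In section 5 we compute the cohomology of the fibers of the open cell. In section 6 we prove theorem \ref{B} and corollary \ref{C}, and in section 7 we prove theorem \ref{D}.

\section{The unitary group Rapoport-Zink spaces and the diamond $\cQ_n$}

For a perfectoid space $S$ over $\ov\F_q$, let $X_S$ and $X'_S=X_S\otimes_FE$ be the Fargues-Fontaine curves of $F$ and $E$. A bar denotes the involution of $X'_S$ over $X_S$. Unless we say otherwise, bundles live on $X'_S$. We write $\BC(\cE)$ for the v-sheaf of global sections of a bundle $\cE$. We use the following facts from \cite[II.2]{FS}.
\begin{itemize}
\item Over a geometric point, every bundle is a sum of stable bundles $\cO(\lambda)$. A subbundle of a trivial bundle $W\otimes\cO$ has degree $\leq0$, with equality if and only if it is $Y\otimes\cO$ for a subspace $Y\subset W$.
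\item $\BC(\cE)$ is a locally spatial diamond, partially proper over $S$, and $(\BC(\cE)\setminus0)/E^\times$ is proper over $S$.
\item $R\Gamma(X_S,\cO)$ is the pro-\'etale cohomology of $S$ with coefficients in $F$. Thus the sections of an $\cO_{X_S}$-torsor form a pro-\'etale $F$-torsor. Line bundles of fixed degree on $X'_S$ correspond to $E^\times$-torsors on $S$.
\item On either curve, $\BC(\cO(1/h))$ is a perfectoid open disc. On $\DD=\BC(\cO_{X'}(1))$ the element $\varpi$ acts by $T\mapsto T^{q^2}$ in a suitable coordinate, and $\DD^*=\DD\setminus0\ra\Div$ is the Lubin-Tate $E^\times$-torsor.
\end{itemize}
Here $\Div$ is the sheaf of divisors $x\subset X'_S$ of degree one. The divisors $x$ and $\bar x$ are disjoint.

Let $\N(S)$ be the set of pairs $(x,\alpha)$, where $x\in\Div(S)$ and $\alpha:V\otimes\cO\ra V'\otimes\cO$ is an isometry outside $x\cup\bar x$, which extends over $x$ to a map whose cokernel is a line bundle on $x$. By adjunction $\alpha^{-1}$ then extends over $\bar x$. The space $\M_\infty=\N\times_{\Div}\Spd\breve E$ is the local Shimura variety at infinite level for $G$ and the cocharacter $(1,0,\dots,0)$, see \cite[lectures 23, 24]{SW}. Its quotients $\M_K$ are smooth rigid spaces of dimension $n-1$. For $F=\Q_p$, the tower of \cite{Sh} is the variant for the group of unitary similitudes, and has the same geometric connected components.

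\begin{definition}
$\cQ_n(S)$ is the set of totally isotropic subbundles $\cF\subset W_n\otimes\cO_{X'_S}$ of rank $n$ which have degree $-1$ at every geometric point of $S$.
\end{definition}

Let $\widetilde{\cQ}_n\ra\cQ_n$ be the $E^\times$-torsor of isomorphisms $\cO(-1)\simeq\det\cF$. The subspace $\cZ(Y)$ is closed, since it is the zero locus of $Y\otimes\cO\ra (W_n\otimes\cO)/\cF$. As $Y^\perp/Y\simeq W_{n-\dim Y}$, the map $\cF\mapsto\cF/(Y\otimes\cO)$ identifies it with $\cQ_{n-\dim Y}$.

\begin{proof}[Proof of theorem \ref{A}]
(1) Consider maps $s:\cO(-1)\ra\bigwedge^nW_n\otimes\cO$ which are nonzero at each geometric point of $S$, and such that $(s,\bar s)$ satisfies the bihomogeneous equations of the variety of Lagrangians in its Pl\"ucker embedding. These equations express the vanishing of sections of line bundles. They therefore define a closed subspace of $\BC(\bigwedge^nW_n\otimes\cO(1))\setminus0$.

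We claim that this subspace is $\widetilde\cQ_n$. It suffices to see that $s$ vanishes nowhere on the curve, and we may assume that $S$ is a geometric point. Then $s$ defines a Lagrangian away from its zeros, which extends to a Lagrangian subbundle $\cF$, and $s$ factors through $\det\cF$. If $s$ had a zero, we would get $\deg\cF\geq0$. Hence $\cF=Y\otimes\cO$ for a Lagrangian $Y\subset W_n$, which is impossible. Thus $\cQ_n=\widetilde\cQ_n/E^\times$ is closed in a projectivized Banach-Colmez space.

(2) Given $(x,\alpha)$, the graphs of $\alpha$ outside $\bar x$ and of $\alpha^{-1}$ outside $x$ glue to a Lagrangian subbundle $\cF$, and
\begin{equation}\label{detF}
\det\cF\simeq\det V'\otimes\cO(-x).
\end{equation}
Conversely, let $\cF\in\cQ_n(S)$ be such that $\cF\ra V'\otimes\cO$ is injective at each geometric point of $S$. This is an open condition. The determinant of this map is a section of a line bundle of degree one. It defines a point $x\in\Div(S)$, and the cokernel of the map is a line bundle on $x$. This cokernel is $(W_n\otimes\cO)/(\cF+V\otimes\cO)$, which is also the cokernel of the adjoint of $\cF\ra V\otimes\cO$. Hence $\cF\ra V\otimes\cO$ is an isomorphism outside $\bar x$, and $\cF$ comes from a unique point of $\N(S)$.

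Next let $\cF$ be a geometric point, and let $\cF_V$, $\cF_{V'}$ be its intersections with $V\otimes\cO$ and $V'\otimes\cO$. The point is in the boundary if and only if $\cF_V\neq0$. The projection to $V\otimes\cO$ embeds $\cF/\cF_{V'}$ in $\cF_V^\perp$. By symmetry, $\cF_V$ and $\cF_{V'}$ have the same rank. Then $\cF/(\cF_V\oplus\cF_{V'})$ is a subsheaf of full rank of $\cF_V^\perp/\cF_V$, which has degree $0$. It follows that $\deg\cF_V+\deg\cF_{V'}\geq-1$. So one of the two subbundles has degree $0$, and comes from a totally isotropic subspace of $V$ or $V'$. This gives the description of the boundary.

Finally, a nonempty quasi-compact open subset of $\cQ_n$ is stable under an open subgroup $K\subset U(W_n)$. Such a subgroup is Zariski dense. So every geometric point $\cF$ has a $K$-translate which is transversal to $V$ at a given point of the curve, and this translate lies in $\N$.

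(3) The graph of $\alpha$ contains $(v,v')$ if and only if $\alpha(v)=v'$. The complement of the special divisors in $\N$ is the complement in $\cQ_n$ of all the $\cZ(Y)$, $Y\neq 0$.
\end{proof}

\begin{remark}\rm
The complement of the special divisors is the locus where $\cF\simeq\cO(-1/n)$. Once such an isomorphism is chosen, the two projections of $\cF$ are two points of the Lubin-Tate space at infinite level for $GL_n(E)$. The only condition on them is that they induce the same skew-hermitian form on $\cO(-1/n)$. So this locus is the quotient by $\mathrm{Aut}(\cO(-1/n))$ of a fiber product of two Lubin-Tate towers over a Banach-Colmez space.
\end{remark}

We define $\cL_\chi=\widetilde\cQ_n\times^{E^\times}\chi$. An element of $U(W_n)$ which fixes a point $\cF$ and acts on $\det\cF$ by $t$ acts on the stalk of $\cL_\chi$ by $\chi(t)$. Since $\det W_n\otimes\cO\simeq\det\cF\otimes(\ov{\det\cF})^{-1}$, the sheaf $\cL_{\nu_E}$ is constant, and equivariantly
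\begin{equation}\label{twist}
\cL_{\chi\nu_E}\simeq\cL_\chi\otimes\nu(\det).
\end{equation}
We write $\chi\sim\chi'$ if the two characters agree on $F^\times$. By Hilbert's theorem 90 this means that $\chi'=\chi\nu_E$ for some $\nu$.

\section{Cell decomposition of $\cQ_n$}

We start with the smallest case.

\begin{lemma}\label{Q1}
We have $\cQ_1\simeq\DD^*/F^\times$, and $\widetilde\cQ_1$ is induced from the $F^\times$-torsor $\DD^*$.
\end{lemma}
\begin{proof}
Let $\varphi$ be the Frobenius relative to $F$. The points of $\DD$ are the functions $s$ with $\varphi^2(s)=\varpi s$. In a suitable orthogonal basis of the anisotropic plane $W_1$, a point of $\widetilde\cQ_1$ is a pair $s_1,s_2\in\DD^*$ with $s_1\varphi(s_1)+\varpi s_2\varphi(s_2)=0$. The divisor of $s_1$ is that of $s_2$ or that of $\varphi(s_2)$. The first case would make $-\varpi$ a norm. So $s_1=u\varphi(s_2)$ with $u\in E^\times$, and the equation becomes $u\bar u=-1$. An element $t\in E^\times$ acts by $(u,s_2)\mapsto(ut/\bar t,ts_2)$. This is transitive on the set of $u$, with stabilizer $F^\times$.
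\end{proof}

Let $[w,w']=\mathrm{Tr}_{E|F}\lan w,w'\ran$, and let $\He_n=W_n\times F$ be the Heisenberg group with the law
\[(w,z)(w',z')=(w+w',\,z+z'+\tfrac12[w,w']).\]
Let $Z\simeq F$ be its center. Write $W_{n+1}=Ee\oplus W_n\oplus Ee'$, where $e,e'$ are isotropic and orthogonal to $W_n$, and $\lan e,e'\ran=1$. Forms are linear in the first variable. We let $(w,z)$ act on $W_{n+1}$ by
\[e\mapsto e,\qquad v\mapsto v-\lan v,w\ran e\quad(v\in W_n),\qquad e'\mapsto e'+w+(z-\tfrac12\lan w,w\ran)e.\]
This identifies $\He_n$ with the unipotent radical of the stabilizer of $Ee$. A Levi subgroup is $m(E^\times)\times U(W_n)$, where $m(t)e=te$ and $m(t)e'=\bar t^{-1}e'$.

We may regard $\He_n$ as a group over the curve $X_S$, and a point $\cF\in\cQ_n(S)$ as the vector subgroup $\cF\times0$ of it.

\begin{definition}
Let $f:\cT_n\ra\cQ_n$ be the space whose fiber $\cT_\cF$ at $\cF$ is the sheaf of sections over $X_S$ of the homogeneous space $\He_n/\cF$.
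\end{definition}

The locally profinite group $U(W_n)\ltimes\He_n$ acts on $\cT_n$. The fiber $\cT_\cF$ is a $Z$-torsor over $B_\cF=\BC((W_n\otimes\cO)/\cF)$. At a geometric point, $B_\cF$ is the product of an open disc with a finite dimensional $E$-vector space.

\begin{proposition}\label{cell}
The complement of $\cZ(Ee)\simeq\cQ_n$ in $\cQ_{n+1}$ is isomorphic to $\cT_n$, equivariantly for $U(W_n)\ltimes\He_n$. The unit section of $\cT_n$ corresponds to $\cZ(Ee')$, and $\cL_\chi$ restricts to $f^*\cL_\chi$. The group $\He_n$ acts trivially on $\cZ(Ee)$ and on the restriction of $\cL_\chi$ to it. The element $m(t)$ acts trivially on $\cZ(Ee)$, and by $\chi(t)$ on this restriction.
\end{proposition}
\begin{proof}
Let $\cF$ be a geometric point outside $\cZ(Ee)$. Then the map $\cF\ra(W_{n+1}/e^\perp)\otimes\cO$ is nonzero, with image of degree $-d\leq0$. Its kernel has rank $n$ and degree $d-1$, and embeds in $(e^\perp/Ee)\otimes\cO=W_n\otimes\cO$ as a totally isotropic subsheaf. Since $W_n$ has no Lagrangian, $d=0$. So the complement of $\cZ(Ee)$ is the locus where this map is surjective.

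On this locus, $\cF$ contains locally on $X_S$ a vector $e'+w+ce$. This vector is isotropic, so it equals $he'$ for a local section $h$ of $\He_n$. Then $h^{-1}\cF=\cF_0\oplus\cO e'$, where $\cF_0\in\cQ_n(S)$ is the image of $\cF\cap(e^\perp\otimes\cO)$. The stabilizer of $\cF_0\oplus\cO e'$ in $\He_n$ is $\cF_0$. Thus giving $\cF$ is the same as giving $\cF_0$ and a section of $\He_n/\cF_0$. The remaining assertions follow from $\det\cF=\det\cF_0\otimes(W_{n+1}/e^\perp)$ on the open cell, and from $\cF=\cF_0\oplus\cO e$ on $\cZ(Ee)$.
\end{proof}

From now on we fix an algebraically closed perfectoid field $C$ over $\ov\F_q$, and we take cohomology after base change to $C$. The fibers of $f$ have no nonempty quasi-compact open and closed subset, because this holds for $B_\cF$. Hence $H^0_c(\cT_n)=0$, and by induction $\cQ_n$ is connected.

\section{Weil representations and the representations $R_n(A)$}

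Let $\psi$ be a nontrivial character of $F$, and $\psi_a(z)=\psi(az)$. For a skew-hermitian space $W$, let $\omega(W)$ be the Weil representation of the semidirect product of $U(W)$ with the Heisenberg group of $W$. We take $\psi$ as central character, and the splitting attached to the unramified quadratic character of $E^\times$, see \cite{HKS}. All theta lifts are defined by restricting $\omega(A\otimes W)$ to $U(A)\times U(W)$. For $a\in F^\times$ we put $\omega_a=\omega(\lan a\ran\otimes W_n)$. This is a representation of $U(W_n)\ltimes\He_n$ on which $Z$ acts by $\psi_a$.

We recall the mixed model. If $\dim A=k$, then
\[\omega(A\otimes W_{n+1})=C_c^\infty(A)\otimes\omega(A\otimes W_n),\qquad (m(t)\phi)(x)=\gamma^k(t)\phi(\bar tx).\]
The group $U(A)\times U(W_n)$ acts in the natural way. With a suitable sign in the coordinate $x$, an element $(w,z)\in\He_n$ acts on the value at $x$ through the element $(x\otimes w,(x,x)z)$ of the Heisenberg group of $A\otimes W_n$.

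Let $\Pi$ be a smooth representation of $U(W_{n+1})$. By the Stone-von Neumann theorem, its twisted coinvariants have the form
\[\Pi_{Z,\psi_a}=\omega_a\otimes\FJ_a(\Pi)\]
for a smooth representation $\FJ_a(\Pi)$ of $U(W_n)$. The functors $\FJ_a$ are exact, and the vanishing of $\FJ_a(\Pi)$ depends only on $a$ modulo norms. We call a representation of $U(W_n)$ \emph{abelian} if $SU(W_n)$ acts trivially. The group $SU(W_{n+1})$ is perfect and generated by the conjugates of $Z$. Hence
\begin{equation}\label{abelian}
\Pi\ \text{is abelian}\iff \FJ_a(\Pi)=0\ \text{for all}\ a\in F^\times.
\end{equation}
The next two lemmas are of a standard kind, cf. \cite{Ku} and \cite{Li}. We give the proofs to fix the normalizations.

\begin{lemma}\label{Kudla}
Let $\dim A=k\geq1$.
\begin{enumerate}
\item We have $\FJ_aR_{n+1}(A)\simeq R_n(A')$ if $A\simeq\lan a\ran\oplus A'$, and $\FJ_aR_{n+1}(A)=0$ if $A$ does not represent $a$. Hence $\FJ_aR_{n+1}(k)\simeq R_n(k-1)$.
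\item There is an exact sequence of representations of $m(E^\times)\times U(W_n)$
\[\gamma^{2n+2-k}\boxtimes R_n(A'')\ra R_{n+1}(A)_{\He_n}\ra\gamma^k\boxtimes R_n(A)\ra0.\]
Here $A''$ is the complement of a hyperbolic plane in $A$, and the first term is zero if $A$ is anisotropic.
\end{enumerate}
\end{lemma}
\begin{proof}
In the mixed model, taking $(Z,\psi_a)$-coinvariants means restricting functions to the set $(x,x)=a$. For $a\neq0$ this set is empty or a single orbit of $U(A)$ with stabilizer $U(A')$. This gives (1).

For $a=0$, the value at the origin gives the third term of (2). The nonzero isotropic vectors $x$ form one orbit with unimodular stabilizer, and the $\He_n$-coinvariants of the fiber at $x$ are $\omega(A''\otimes W_n)$. This gives $R_n(A'')$. To compute the action of $m(t)$ on it, we may compose with an element of $U(A)$ which multiplies $x$ by $\bar t$ and fixes $A''$. We get a factor $\gamma^k(t)$ from the formula above, a factor $\gamma^{2n}(t)$ from the coinvariants of the fiber, and a factor $|t|_E^{1-k}=\gamma^{2-2k}(t)$ from the invariant measure on the orbit.
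\end{proof}

\begin{lemma}\label{irred}
For $1\leq k=\dim A\leq n-1$, the representation $R_n(A)$ is irreducible, self-dual and not abelian. The two summands of $R_n(k)$ are not isomorphic.
\end{lemma}
\begin{proof}
We use induction on $k$. Let $\Pi$ be a nonzero subquotient of $R_n(A)$. By lemma \ref{Kudla} (2), the trivial character of $m(F^\times)\subset SU(W_n)$ does not occur in $\Pi_{\He_{n-1}}$. So $\Pi$ is not abelian, and $\FJ_a(\Pi)\neq0$ for some $a$.

We claim that $\FJ_{a'}(\Pi)\neq0$ for every $a'$ represented by $A$. This is clear if $k=1$. If $k\geq2$, then by induction $\FJ_b\FJ_a(\Pi)\neq0$ for some $b$. Consider the center of the unipotent radical of the stabilizer of an isotropic plane $Ee\oplus Ee_2$, with $e_2\in W_{n-1}$. It is the product of $Z$, of $Ee_2\subset\He_{n-1}$, and of the center of $\He_{n-2}$. Taking coinvariants in this order, we see that $\Pi$ has nonzero coinvariants for the character given by the hermitian form $\lan a,b\ran$. This form is isometric to some $\lan a',b'\ran$, and conjugation by $GL_2(E)$ proves the claim.

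Since $\FJ_{a'}R_n(A)$ is irreducible, $R_n(A)$ cannot have both a nonzero subrepresentation and a nonzero quotient by it. The two summands of $R_n(k)$ are distinguished by $\FJ_a$. Finally, by \cite[chapitre 4, II]{MVW} the contragredient of an irreducible representation is its conjugate by a suitable conjugate linear map. This takes $R_n(A)$ to $R_n(-A)$, and $-A\simeq A$ because $-1$ is a norm.
\end{proof}

\section{The cohomology of the open cell}

Let $O\subset L$ be the ring of integers of a sufficiently large finite extension of $W(\ov\F_\ell)[1/\ell]$, and $\Lam=O/\ell^r$. We use the six operations of \cite{Sch}. All constructions below are compatible with varying $r$. The ring $O$ contains $1/p$ and the values of $\psi$, so the Weil representations are defined over $O$ and the Stone-von Neumann theorem holds over $\Lam$. The closed subgroups of $\He_n$ are increasing unions of pro-$p$ groups. Their twisted coinvariants are therefore exact, and commute with pullback and with $R\Gamma(\cQ_n,-)$.

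We define $U(W_n)$-equivariant complexes $G_{a,n}$ on $\cQ_n$, for $a\in F$, by
\[(Rf_!\Lam)_{Z,\psi_a}=\omega_a\otimes G_{a,n}\quad(a\neq0),\qquad (Rf_!\Lam)_{\He_n}=G_{0,n}.\]

\begin{proposition}\label{key}
There are equivariant isomorphisms $G_{a,n}\simeq\cL_{\gamma^{-1}}[-1]$ for $a\neq0$, and $G_{0,n}\simeq\cL_{\gamma^{-2}}[-2]$.
\end{proposition}

Put $d=1$ if $a\neq0$, and $d=2$ if $a=0$. We need two lemmas.

\begin{lemma}\label{rankone}
If we forget the group action, then $G_{a,1}\simeq\cL_\chi[-d]$ for some character $\chi$.
\end{lemma}
\begin{proof}
Let $g:B\ra\cQ_1$ be the family of discs $B_\cF$. It is a twist of $\DD$ by $\widetilde\cQ_1$. Translations and $O_E^\times$ act trivially on $H^2_c(\DD)$. So $G_{0,1}=Rg_!\Lam$, and this is $\cL_\chi[-2]$ with $\chi$ unramified.

Let $a\neq0$. We claim that
\begin{equation}\label{square}
G_{a,1}\otimes G_{-a,1}\simeq G_{0,1}.
\end{equation}
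Let $\mathcal K$ be the rank one local system on $B$ obtained from the torsor $\cT_1$ and $\psi_a$, so that $Rg_!\mathcal K=\omega_a\otimes G_{a,1}$. We push forward $\mathcal K\boxtimes\mathcal K^{-1}$ along the difference map $B\times_{\cQ_1}B\ra B$. At a geometric point $(\cF,u)$ the stalk is the compactly supported cohomology of $B_\cF$ with coefficients in $y\mapsto\mathcal K_{y+u}\otimes\mathcal K_y^{-1}$.

We regard $\cF$ as a bundle on $X$, so that $(W_1\otimes\cO)/\cF\simeq\cO_X(1/2)$. Pushing out $W_1\otimes\cO$ along $[u,\cdot]:\cF\ra\cO_X$ gives an extension
\[0\ra\cO_X\ra\cE_u\ra\cO_X(1/2)\ra0.\]
Let $P_y$ be the $\cO_X$-torsor of lifts of $y$ to $\He_1/\cF$. A local lift $w\in W_1\otimes\cO$ of $y$ trivializes $P_y$, and replacing $w$ by $w+c$, with $c\in\cF$, changes the trivialization by $-\frac12[y,c]$. If $w'$ is a local lift of $u$ and is changed by $c'$, the torsor $P_{y+u}-P_y-P_u$ thus has the cocycle $-\frac12([u,c]+[y,c'])$. The function $\frac12[w,w']$ changes by $\frac12([y,c']-[u,c])$, so this cocycle is equivalent to $-[u,c]$. Up to sign, this is the cocycle of the torsor of lifts of $y$ to $\cE_u$. Hence our stalk is the complex of $(F,\psi_{\pm a})$-coinvariants of $R\Gamma_c(\BC(\cE_u),\Lam)$.

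The extension splits if and only if $[u,\cdot]$ extends to $W_1\otimes\cO$, that is, $u\in W_1\subset B_\cF$. If it does not split, then $\cE_u$ has no nonzero map to $\cO_X$, so $\cE_u\simeq\cO_X(1/3)$. Then $\BC(\cE_u)$ is a disc, $F$ acts trivially on its cohomology, and the stalk vanishes.

We may therefore replace $\cT_1\times_{\cQ_1}\cT_1$ by the closed subspace of pairs in the same $\He_1$-orbit. This subspace is induced from the diagonal. We get an $\He_1\times\He_1$-equivariant isomorphism
\[\omega_a\otimes\omega_{-a}\otimes G_{a,1}\otimes G_{-a,1}\simeq C_c^\infty(\He_1)_{Z,\psi_a}\otimes Rg_!\Lam.\]
Since $C_c^\infty(\He_1)_{Z,\psi_a}\simeq\omega_a\otimes\omega_{-a}$, this proves (\ref{square}).

Multiplication by an element of $E$ of norm $-1$ extends to an automorphism of $\He_1$ which preserves every $\cF$ and inverts $Z$. So $G_{-a,1}\simeq G_{a,1}$, and by (\ref{square}) the complex $G_{a,1}[1]$ is a rank one local system with square $G_{0,1}[2]$. All of this is defined over $\ov\F_q$. By lemma \ref{Q1}, in the limit over $r$ this local system is a character $W'\ra O^\times$, where $W'\subset W_E$ is the inverse image of $F^\times\subset E^\times$. On the inertia subgroup of $W'$ it has order at most $2$. The tame quotient of this subgroup is procyclic and surjects onto $\F_q^\times$, which has even order. As $p>2$, the character factors through $F^\times$. We extend it to $E^\times$.
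\end{proof}

\begin{lemma}\label{restrict}
\begin{enumerate}
\item The restriction of $G_{a,n+1}$ to the open cell $\cT_n$ is $f^*G_{a,n}$, equivariantly for $\He_n$.
\item The restriction of $G_{a,n+1}$ to $\cZ(Ee)$ is $G_{a,n}$, equivariantly for $U(W_n)$, and $m(t)$ acts on it by $\gamma^{-d}(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inverse image of $e^\perp$ in $\He_{n+1}$ is $\He_n\times Ee$.

(1) If $\cF$ is in the open cell, then $\cF+e^\perp\otimes\cO=W_{n+1}\otimes\cO$. So $\He_{n+1}/\cF$ is the quotient of $\He_n\times Ee$ by $\cF\cap(e^\perp\otimes\cO)$, and it is a torsor under $\cO e$ over $\He_n/\cF_0$. Thus $\cT_\cF\ra\cT_{\cF_0}$ is an $Ee$-torsor, and the $Ee$-coinvariants of the cohomology of $\cT_\cF$ are the cohomology of $\cT_{\cF_0}$. Likewise, the $Ee$-coinvariants of $\omega_a$ for $W_{n+1}$ are $\omega_a$ for $W_n$. Both identifications are invariant under the unipotent radical of the stabilizer of $Ee$.

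(2) If $\cF=\cF_0\oplus\cO e$, then the $\He_{n+1}$-space $\cT_\cF=\cT_{\cF_0}\times Ee'$ is induced from the $(\He_n\times Ee)$-space $\cT_{\cF_0}$. So its cohomology is compactly induced, and $m(t)$ acts by $\phi(x)\mapsto\phi(\bar tx)$. For $a\neq0$, comparison with the mixed model leaves the factor $\gamma^{-1}(t)$. For $a=0$, integration over $x$ gives the factor $|t|_E^{-1}=\gamma^{-2}(t)$.
\end{proof}

\begin{proof}[Proof of proposition \ref{key}]
The isotropic vectors span $W_{n+1}$, so the translates of the open cell cover $\cQ_{n+1}$. By the two lemmas, every $G_{a,n}[d]$ is a local system of rank one.

Let $\chi$ be as in lemma \ref{rankone}. We show by induction that $\cL_n=G_{a,n}[d]\otimes\cL_\chi^{-1}$ is constant. If $\cL_n$ is constant, then $\cL_{n+1}$ is $\He_n$-equivariantly constant on $\cT_n$. It is also constant on $\cZ(Ee)$. There $\He_n$ acts by a character normalized by $m(E^\times)$, hence trivially. We get an exact sequence
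\[H^0(\cQ_{n+1},\cL_{n+1})_{\He_n}\ra H^0(\cZ(Ee),\cL_{n+1})\ra H^1_c(\cT_n,\Lam)_{\He_n}=H^1(\cQ_n,G_{0,n})=0.\]
So a generating section over $\cZ(Ee)$ extends to $\cQ_{n+1}$, and it generates everywhere by connectedness.

For $n\geq2$, the group $U(W_n)$ acts on the constant sheaf $\cL_n$ by a character $\nu(\det)$. By (\ref{twist}), $G_{a,n}[d]\simeq\cL_{\chi\nu_E}$ equivariantly. The action of $m(t)$ on $\cZ(Ee)$ shows that $\chi\nu_E=\gamma^{-d}$. The case $n=1$ follows by restriction.
\end{proof}

The $Z$-orbit of the unit section is a closed subspace $F\times\cQ_n\subset\cT_n$. Restricting to it and taking $(Z,\psi_a)$-coinvariants, we get a morphism $\omega_a\otimes\cL_{\gamma^{-1}}[-1]\ra\Lam$. It gives a $U(W_n)$-equivariant map
\[\kappa_a:\omega_a\longrightarrow H^1(\cQ_n,\cL_\gamma).\]

\begin{lemma}\label{kappaA}
Let $A=\lan a_1,\dots,a_k\ran$. The cup product
\[\kappa_A=\kappa_{a_1}\cup\cdots\cup\kappa_{a_k}:\omega(A\otimes W_n)\longrightarrow H^k(\cQ_n,\cL_{\gamma^k})\]
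factors through $R_n(A)$, and its image depends only on the isometry class of $A$.
\end{lemma}
\begin{proof}
We repeat the construction of $\cT_n$ for the Heisenberg group of $A\otimes W_n$ and the Lagrangian $A\otimes\cF$. By the K\"unneth formula, the $\psi$-coinvariants of the relative cohomology are $\omega(A\otimes W_n)\otimes\cL_{\gamma^{-k}}[-k]$, and restriction to the orbit of the unit section gives $\kappa_A$. This description involves no basis of $A$. The group $U(A)$ acts on the whole construction, and $\kappa_A$ is invariant for this geometric action.

The geometric action differs from the Weil representation by a character of $U(A)$. Let $\lan a\ran\subset A$ be a nondegenerate line. In both actions, $t\in U(\lan a\ran)=E^1$ acts only on the corresponding factor, and there it acts as the central element $t\in U(W_n)$. The two actions of this central element differ by $\gamma^{-1}(t^n)=1$. The groups $U(\lan a\ran)$ generate $U(A)$, so the character is trivial.
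\end{proof}

\section{The cohomology of $\cQ_n$}

A complex of smooth representations is called admissible if its invariants under each open pro-$p$ subgroup form a perfect complex.

\begin{proposition}\label{duality}
The complex $R\Gamma(\cQ_n,\cL_\chi)$ with coefficients in $\Lam$ is admissible. Its smooth dual is $R\Gamma(\cQ_n,\cL_{\delta\chi^{-1}})[2n]$, where $\delta$ is one of the characters $\gamma^{\pm2n}$.
\end{proposition}
\begin{proof}
Let $P$ be the Siegel parabolic of the quasi-split unitary group in $2n$ variables. Then $[\cQ_n/U(W_n)]$ is the open substack of $\mathrm{Bun}_P$ where the Lagrangian has degree $-1$ and the ambient bundle is the basic bundle $W_n\otimes\cO$. By the main theorem of \cite{HI}, the stack $\mathrm{Bun}_P$ is cohomologically smooth, and its dualizing complex is a shift of the rank one local system attached to the modulus character of $P$. Here the dimension is $n$ and the modulus character is $|\det|_E^n=\gamma^{2n}(\det)$. The sign depends on conventions, and we determine it below. The classifying stack of the unimodular group $U(W_n)$ has trivial dualizing complex. So the duality is Verdier duality for the proper map from $[\cQ_n/U(W_n)]$ to this stack.

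Over the residue field of $O$, it follows that the invariants of each cohomology group are isomorphic to their bidual. So they are finite dimensional. The complex is bounded, and admissibility over $\Lam$ follows.
\end{proof}

We now pass to characteristic zero. Put
\[M_n(\chi)=\varinjlim_KR\varprojlim_rR\Gamma(\cQ_n,\cL_\chi/\ell^r)^K,\qquad H^i(\cQ_n,\cL_\chi)=H^i(M_n(\chi))\otimes_OL,\]
where $K$ runs through the open pro-$p$ subgroups of $U(W_n)$. These are the groups of theorem \ref{B}, and we abbreviate them to $H^i_n(\chi)$. The complex $M_n(\chi)$ is admissible over $O$, and its reductions are the complexes above. An admissible complex over $O$ is recovered from its reductions by this formula. Hence compatible morphisms between the reductions of admissible complexes lift to $O$, and an equality of cohomology classes can be checked modulo all $\ell^r$. In particular the duality and the maps $\kappa_a$, $\kappa_A$ are defined over $L$.

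An admissible representation over $O$ is a direct sum of finitely generated $O$-modules. By Kulikov's theorem, each of its $O$-submodules is a direct sum of cyclic modules. We will use this twice.

\begin{proposition}\label{recursion}
For $a\in F^\times$ we have $\FJ_aH^i_{n+1}(\chi)\simeq H^{i-1}_n(\chi\gamma^{-1})$. There is a long exact sequence of representations of $U(W_n)$
\[\cdots\ra H^{i-2}_n(\chi\gamma^{-2})\ra H^i_{n+1}(\chi)_{\He_n}\xrightarrow{\ \res\ }H^i_n(\chi)\xrightarrow{\ \partial\ }H^{i-1}_n(\chi\gamma^{-2})\ra\cdots,\]
where $\res$ is restriction to $\cZ(Ee)$, so that $\res\circ m(t)=\chi(t)\,\res$.
\end{proposition}
\begin{proof}
Over $\Lam$, we take coinvariants in the excision triangle of proposition \ref{cell} and apply proposition \ref{key}. To lift the result to $O$, we must know that the coinvariants of $H=H^i(M_{n+1}(\chi))$ are admissible. For $H_{\He_n}$, as a representation of the Levi subgroup, this holds because Jacquet functors preserve admissibility over noetherian $\Z[1/p]$-algebras \cite{DHKM}.

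Let $K\subset U(W_n)\ltimes\He_n$ be a small open pro-$p$ subgroup, and let $K_1\subset1+\varpi O_F$ be an open subgroup such that $m(K_1)$ normalizes $K$. As a $Z$-module, $H^K$ is the space of compactly supported sections of a sheaf on $F$, with stalk $(H_{Z,\psi_a})^K$ at $a$. The group $m(K_1)$ acts simply transitively on the compact open set $aK_1^2$. So the stalk is isomorphic to the module of $m(K_1)$-invariant sections over this set, which is a submodule of $H$. It is therefore a direct sum of cyclic modules. Its reduction modulo $\ell$ has finite length by the torsion case, so it is finitely generated.
\end{proof}

Let $\epsilon\in H^1_n(1)$ be the invariant class given by the torsor $\widetilde\cQ_n$ and the valuation of $E^\times$.

\begin{proposition}\label{vanishing}
\begin{enumerate}
\item We have $H^*_n(\chi)=0$ unless $\chi\sim\gamma^k$ with $0\leq k\leq2n$. Moreover $\delta=\gamma^{2n}$.
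\item $H^*_n(1)$ has the basis $1,\epsilon$. If $k\neq0,2n$, then $H^*_n(\gamma^k)$ has no nonzero abelian subquotient.
\item For $0\leq k\leq n$, we have $H^i_n(\gamma^k)=0$ unless $k<n$ and $i\in\{k,k+1\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $n=1$. The groups $H^0(\DD^*)$ and $H^1(\DD^*)$ have rank one, and the others vanish. The group $O_F^\times$ acts trivially on them, and pullback by $\varpi$ acts by $1$ and $q^2$ respectively. By lemma \ref{Q1}, a class $c$ contributes to $H^*_1(\chi)$ when $t^*c=\chi(t)^{-1}c$ for $t\in F^\times$, and it then contributes in two consecutive degrees. So $H^*_1(1)$ has the basis $1,\epsilon$, the space $H^*_1(\gamma^2)$ has dimension one in degrees $1$ and $2$, and $H_1^*(\chi)=0$ unless $\chi\sim1$ or $\chi\sim\gamma^2$. By duality $\delta=\gamma^2$, and all these representations are abelian.

Assume the proposition for $n$. If $\chi$ is not equivalent to any $\gamma^k$ with $0\leq k\leq2n+2$, then by proposition \ref{recursion} all $\FJ_aH^*_{n+1}(\chi)$ and $H^*_{n+1}(\chi)_{\He_n}$ vanish. So $H^*_{n+1}(\chi)=0$ by (\ref{abelian}). Since $H^{2n+2}_{n+1}(\delta)\neq0$, this also determines $\delta$, and (1) is proved. For $\chi=1$ the same argument gives $H^*_{n+1}(1)=H^*_{n+1}(1)_{\He_n}\simeq H^*_n(1)$.

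Let $\Pi$ be an irreducible abelian subquotient of $H^*_{n+1}(\gamma^k)$. Then $\Pi=\Pi_{\He_n}$, and $m(F^\times)$ acts trivially on it. If $\Pi$ occurs in the image of $\res$, then $k=0$. Otherwise it occurs in $H^*_n(\gamma^{k-2})$, and $k\in\{2,2n+2\}$. By duality the same restrictions apply to $2n+2-k$. So the case $k=2$ is only possible for $n=1$. In that case $H^*_2(\gamma^2)$ is abelian, because $H_1^*(\gamma)=0$. Hence $\res=0$, and $\partial:H^*_1(\gamma^2)\ra H^*_1(1)$ is injective. Both spaces have dimension two, so $H^*_2(\gamma^2)=0$. This proves (2).

For $1\leq k\leq n+1$, it follows that $H^i_{n+1}(\gamma^k)$ vanishes whenever $H^{i-1}_n(\gamma^{k-1})$ does. This proves (3).
\end{proof}

\begin{lemma}\label{surj}
The map $\res:H^i_{n+1}(\gamma^k)\ra H^i_n(\gamma^k)$ is surjective if $k\neq n+1$.
\end{lemma}
\begin{proof}
If it is not, the image of $\partial$ is a nonzero common subquotient of $H^*_n(\gamma^k)$ and $H^*_n(\gamma^{k-2})$. By (\ref{abelian}), we can apply functors $\FJ_a$ to it until we reach a nonzero abelian representation, say after $j\leq n-1$ steps. By propositions \ref{recursion} and \ref{vanishing}, both $k-j$ and $k-j-2$ lie in $\{0,2(n-j)\}$. Hence $n-j=1$ and $k-j=2$, so $k=n+1$.
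\end{proof}

\begin{proposition}\label{generation}
For $1\leq k\leq n-1$, the space $H^i_n(\gamma^k)$ is spanned by the products $\kappa_a(\omega_a)\cup H^{i-1}_n(\gamma^{k-1})$, $a\in F^\times$.
\end{proposition}
\begin{proof}
Let $I$ be the span of these products. Let $\res':H^i_{n+1}(\gamma^k)\ra H^i_n(\gamma^k)$ be the restriction to $\cZ(Ee')$. It is surjective by lemma \ref{surj}, since $Ee'$ is conjugate to $Ee$.

Suppose that $v\in H^i_{n+1}(\gamma^k)$ satisfies $\res(v)=0$. Its restriction to $F\times\cQ_n\subset\cT_n$ is the function $\phi(z)=\res'(z^{-1}v)$ on $Z$. This function is locally constant. It has compact support, because $v$ is smooth and the lines $z\cdot Ee'$ tend to $Ee$ as $z\ra\infty$. Consider the class of $v$ in
\[H^i_{n+1}(\gamma^k)_{Z,\psi_a}=\omega_a\otimes H^{i-1}_n(\gamma^{k-1}).\]
Its image under cup product with $\kappa_a$ is $\int\phi(z)\psi_a(z)dz$. Indeed, after scaling $v$ we can check this modulo $\ell^r$. There $v$ comes from $H^i_c(\cT_n)$, and the equality is the definition of $\kappa_a$. So the Fourier transform of $\phi$ takes values in $I$ on $F^\times$, and hence on $F$. Therefore $\res'(v)=\phi(0)\in I$.

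Applying this to the elements $hv-v$, with $h\in\He_n$ and $v$ arbitrary, we see that the surjection $H^i_{n+1}(\gamma^k)\ra H^i_n(\gamma^k)/I$ induced by $\res'$ is invariant under $\He_n$. It is also invariant under the opposite unipotent radical, which acts trivially on $\cZ(Ee')$. These two groups generate $SU(W_{n+1})$. By proposition \ref{vanishing} (2) the surjection is zero.
\end{proof}

\begin{proof}[Proof of theorem \ref{B}]
By (\ref{twist}) and proposition \ref{vanishing} (1), it suffices to treat $\chi=\gamma^k$ with $0\leq k\leq2n$. By duality and lemma \ref{irred} we may assume $k\leq n$. Then proposition \ref{vanishing} gives the case $k=0$ and all the vanishing.

Let $1\leq k\leq n-1$. By proposition \ref{generation} and lemma \ref{kappaA}, the maps
\[\textstyle\sum_A\kappa_A:R_n(k)\ra H^k_n(\gamma^k),\qquad \sum_A\kappa_A\cup\epsilon:R_n(k)\ra H^{k+1}_n(\gamma^k)\]
are surjective. Apply $\FJ_a$ to one of them. By lemma \ref{Kudla}, proposition \ref{recursion} and induction on $n$, both source and target become isomorphic to $R_{n-1}(k-1)$, which has finite length. So the map becomes an isomorphism. Its kernel is therefore abelian by (\ref{abelian}), and it is zero by lemma \ref{irred}.
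\end{proof}

The proof also shows that
\begin{equation}\label{eps}
\cup\,\epsilon:H^k_n(\gamma^k)\xrightarrow{\ \sim\ }H^{k+1}_n(\gamma^k)\qquad(0\leq k\leq n-1).
\end{equation}

\begin{proof}[Proof of corollary \ref{C}]
Put $s=2n-2j\geq n+1$. The subspaces $Y$ which define special cycles are dense among all totally isotropic subspaces of dimension $j$. By smoothness, a class which vanishes on all special cycles vanishes on all $\cZ(Y)$ with $\dim Y=j$. So these classes form a subrepresentation. It is proper, since the restriction $H^s_n(\gamma^s)\ra H^s_{n-j}(\gamma^s)=L$ is surjective by lemma \ref{surj}.

It remains to see that this restriction kills $R_n(A^-)$. It is a composite of maps $R_{n'}(k)\ra R_{n'-1}(k-2)$ with $k=2n'-s$. Each of them factors through the Jacquet module, and $m(t)$ acts on the target by $\gamma^s\neq\gamma^k$. By lemmas \ref{Kudla} (2) and \ref{irred}, it sends $R_{n'}(A)$ into $R_{n'-1}(A'')$, and to zero if $A$ is anisotropic. Starting from $A^-$, we reach the anisotropic plane after $j-1$ steps.
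\end{proof}

\section{Cohomological application of the compactification: characters of the Weil group}

By (\ref{detF}) and Lubin-Tate theory, the restriction of $\cL_\chi$ to $\N$ is the pullback of the character $\chi$ of $W_E$, with the action of $J_b$ twisted by $\chi(\det)$. The normalization of the reciprocity map can be read off from $H^2_1(\gamma^2)\neq0$. This shows that $\gamma^2=|\cdot|_E$ corresponds to the Tate twist $L(1)$, as in the introduction.

Fix irreducible supercuspidal representations $\pi$ and $\rho$, and put $U^i=U^i(\pi,\rho)$ and $\tau_\chi=\pi\boxtimes(\rho^\vee\otimes\chi(\det))$.

\begin{proposition}\label{HS}
There is a spectral sequence
\[H^a(W_E,U^b\otimes\chi)\Longrightarrow\Hom_{G\times J_b}(\tau_\chi,H^{a+b}_n(\chi)).\]
\end{proposition}
\begin{proof}
The center of $G\times J_b$ is compact. So there is an idempotent matrix coefficient $\mathbf e$ in its Hecke algebra such that $\mathbf e\Pi\simeq\Hom(\tau_\chi,\Pi)$ for all smooth $\Pi$. After enlarging $O$, choose $N\geq 1$ such that $\mathbf f=\ell^N\mathbf e$ takes values in $O$. Choose an open pro-$p$ subgroup $K\times K'\subset G\times J_b$ under which $\mathbf f$ is bi-invariant. As $\mathbf f$ is a cusp form, it kills every representation over $\Lam$ which is induced from a proper parabolic subgroup, with trivial action of the unipotent radical.

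We stratify the boundary of $\N$ by the dimension of the largest subspace $Y\subset V$ with $Y\otimes\cO\subset\cF$. Where this subspace is zero, we stratify by the dimension of the analogous subspace of $V'$. By theorem \ref{A}, each stratum is induced from the stabilizer of a nonzero $Y$ in $G$ or $J_b$, acting on an open subspace of $\cZ(Y)$. The unipotent radical of this stabilizer acts trivially on $\cZ(Y)$ and on $\det\cF$. So a fixed power of $\mathbf f$ kills the cohomology of the boundary, for all $r$. Consequently $R\Gamma_c(\N,\cL_\chi/\ell^r)$ and $R\Gamma(\cQ_n,\cL_\chi/\ell^r)$ become isomorphic when we take $K\times K'$-invariants, pass to the limit over $r$, and invert $\mathbf f$. We compute both sides.

The space $\Div$ is proper, and after base change to $C$ its cohomology with coefficients in a complex of $W_E$-modules is the cohomology of $W_E$, by \cite[IV.7.1]{FS}. By \cite[IX.3.1]{FS}, $R\Gamma_c(\M_K\times\mathbb{C}_p,O)$ is represented by a bounded complex of finitely generated projective smooth $J_b$-modules. The function $\mathbf f$ has finite rank on its terms. So, up to errors killed by a fixed power of $\mathbf f$, the cohomology modulo $\ell^r$ in degree $b$ is the reduction of a $W_E$-stable lattice in the finite dimensional space $U^b$. The Leray spectral sequence for $\N\ra\Div$ then has the stated $E_2$-term, and its abutment is finite dimensional.

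On the other side, put $H=\mathbf fH^i(M_n(\chi))$. This is a direct sum of cyclic modules, so its Tate module is zero, and we obtain the completion of $H$ with $\ell$ inverted. This can only be finite dimensional if $H$ has finite rank and bounded torsion. In that case it equals $H[1/\ell]$, and $H\otimes L=\mathbf eH^i_n(\chi)$.
\end{proof}

We recall three facts on the theta correspondence. The full theta lift of an irreducible supercuspidal representation is irreducible or zero (\cite{Ku}, \cite[chapitre 3]{MVW}). A nonzero full theta lift has a unique irreducible quotient \cite{Wa}. For an irreducible representation of $U(A)$, the dimensions of first occurrence in the two Witt towers of a given parity add up to $2\dim A+2$ \cite{SZ}.

\begin{lemma}\label{seesaw}
The representation $\pi\boxtimes\rho^\vee$ occurs in $R_n(A)$ if and only if $\pi$ and $\rho$ have the same nonzero theta lift to $U(A)$. It then has multiplicity one, and $\dim A=n-1$. There is at most one such $A$.
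\end{lemma}
\begin{proof}
We have $\omega(A\otimes W_n)=\omega(A\otimes V)\otimes\omega(A\otimes V')^\vee$. Writing $\theta$ for the lift to $U(A)$, we get
\[\Hom_{G\times J_b}(R_n(A),\pi\boxtimes\rho^\vee)=\Hom_{U(A)}(\theta(\pi)\otimes\theta(\rho)^\vee,L).\]
This gives the criterion and the multiplicity. Suppose that $\sigma=\theta(\pi)\simeq\theta(\rho)\neq0$. If $\sigma$ occurred for a smaller space in the Witt tower of $V$, then by the mixed model its full lift to $G$ would have a nonzero map to a parabolically induced representation. Its unique irreducible quotient $\pi$ would then not be supercuspidal. The same holds for $V'$. So both dimensions of first occurrence equal $n$, and $2n=2\dim A+2$. Finally the two first occurrences of $\pi$ add up to $2n+2$, so at most one of them is $\leq n-1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{D}]
By theorem \ref{B} and lemma \ref{seesaw}, the abutment in proposition \ref{HS} vanishes unless $\chi\sim\gamma^{n-1}$ or $\chi\sim\gamma^{n+1}$. Let $\chi=\gamma^{n-1}\nu_E^{-1}$. On $J_b$ we have $\chi(\det)=\nu(\det)^{-2}$. So the abutment is the multiplicity space of $(\pi\otimes\nu(\det))\boxtimes(\rho\otimes\nu(\det))^\vee$ in $R_n(n-1)$, placed in degrees $n-1$ and $n$. This space has dimension one if condition (2) holds, and it is zero otherwise.

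The only irreducible representations of $W_E$ with nonzero cohomology are $L$, in degrees $0,1$, and $L(1)$, in degrees $1,2$. Let $\Xi$ be the finite set of characters which occur in some $U^i$. They take unit values, since $U^i$ has a stable lattice. For $\xi\in\Xi$, let $\xi_1$ and $\xi_1(-j)$ be the highest and the lowest Tate twist of $\xi$ in $\Xi$. For $\chi=\xi_1^{-1}$, and also for $\chi=\xi_1^{-1}(j+1)$, the spectral sequence has two adjacent nonzero columns and no others. So its abutment is nonzero. This forces $j=0$ and $\xi^{-1}\sim\gamma^{n-1}$.

Now let $\xi=\gamma^{1-n}\nu_E$ be arbitrary and $\chi=\xi^{-1}$. We have just seen that $\xi(1)\notin\Xi$. Thus the two columns consist of the invariants and the coinvariants of Frobenius on the generalized $1$-eigenspaces of the unramified parts of the $U^i\otimes\chi$. If condition (2) fails, all these eigenspaces vanish. If it holds, only the one for $i=n-1$ is nonzero, and Frobenius has a single Jordan block on it. Cup product with $\epsilon$ is, up to sign, the natural map from invariants to coinvariants. It is an isomorphism by (\ref{eps}), so the block has size one.
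\end{proof}

\end{document}
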